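# A short proof of a uniform lower bound on Lyapunov exponents over the 2D stochastic Navier–Stokes flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hairer, Punshon-Smith, Rosati and Yi proved that the top Lyapunov exponent of the advection–diffusion equation, and of the linearised Navier–Stokes equation, driven by the 2D stochastic Navier–Stokes flow is at least $-C_q\kappa^{-q}$ for every $q>3$. Here $\kappa$ is the diffusivity. We give a short proof that uses energy estimates and the density of a single Gaussian random variable. It treats both equations at once. Under the same hypotheses, it gives the stronger bound $-C$, uniformly in $\kappa\in(0,1]$.

## 1. The result

We work on $\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$ with normalised measure. Scalars and velocity fields have mean zero, and velocity fields are divergence free. Write
$$\|f\|_m^2=\sum_{k\ne0}|k|^{2m}|\hat f(k)|^2,\qquad \|f\|=\|f\|_0 .$$
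Let $\langle\cdot,\cdot\rangle_m$ be the corresponding inner product and $\mathbf P$ the Leray projection.

Fix $\alpha>10$ and $\sigma>0$. The velocity solves
$$du=\big(\Delta u-\mathbf P(u\cdot\nabla u)\big)\,dt+dW,\qquad W_t=\sigma\sum_{k\ne0}|k|^{-\alpha/2}\beta_k(t)\,e_k. \tag{1}$$
Here $(e_k)$ is the usual real orthonormal trigonometric basis of divergence-free fields, and the $\beta_k$ are independent Brownian motions. We draw $u_0$ from the unique invariant measure $\mu$, independently of $W$, so that $u$ is stationary.

For $\kappa\in(0,1]$, consider either of the equations
$$\partial_t\varrho+u\cdot\nabla\varrho=\kappa\Delta\varrho, \tag{A}$$
$$\partial_t\varrho+u\cdot\nabla\varrho+\Delta u\cdot\nabla(-\Delta)^{-1}\varrho=\kappa\Delta\varrho. \tag{L}$$
These are the advection–diffusion equation and the linearised vorticity equation. The top Lyapunov exponent is the deterministic almost sure limit
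$$\lambda_1^\kappa=\lim_{t\to\infty}\frac1t\log\sup_{\|\varrho_0\|=1}\|\varrho_t\|\in[-\infty,\infty).$$

**Theorem.** *There is a constant $C=C(\alpha,\sigma)$ such that, for both (A) and (L),*
$$\lambda_1^\kappa\ge -C\qquad\text{for all }\kappa\in(0,1].$$
*Moreover, in case (A), every deterministic nonzero $\varrho_0\in H^1$ satisfies*
$$\limsup_{T\to\infty}\frac1T\int_0^T\mathbb E\,\frac{\|\nabla\varrho_t\|^2}{\|\varrho_t\|^2}\,dt\le\frac C\kappa. \tag{2}$$

### Previous results

In exactly this setting, Hairer, Punshon-Smith, Rosati and Yi [HPRY, Theorem 2.1] proved that $\lambda_1^\kappa\ge-C_q\kappa^{-q}$ for every $q>3$. To my knowledge, this is the best previous bound and theirs is the only previous proof. It extends the spectral median method of Hairer and Rosati [HR]. It combines a third-order Wiener chaos expansion, paraproduct estimates, a stopping-time iteration and regularity theory for the projective process $\varrho_t/\|\varrho_t\|$.

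For (A), Bedrossian, Blumenthal and Punshon-Smith [BBP] proved the upper bound $\lambda_1^\kappa\le-c<0$, uniformly in $\kappa$. A matching lower bound is the form of the Batchelor scale conjecture of Miles and Doering [MD] posed in [HPRY]. Punshon-Smith and Rosati [PR] record it as open. Uniform lower bounds are known for white-in-time velocities, by Chemnitz and Chemnitz [CC] and Stacy [S]. Those proofs rely on an Itô correction in the scalar equation, which is absent here.

### What is new

The Theorem contains [HPRY, Theorem 2.1], since $\kappa^{-q}\ge1$, and it gives the conjectured exponent $q=0$. The proof uses none of the machinery listed above and no result of [HPRY]. In particular, we bypass their intermediate fixed-time estimate on the projective process [HPRY, Theorem 2.2], which we do not reprove.

The argument has three steps. Put
$$\ell=1+\log(1/\kappa).$$

1. A short pulse in the velocity moves part of the solution to a frequency of order one.
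2. A disturbance at such a frequency survives for a time of order $\ell$, losing only a power of $\kappa$. So the solution can end up very small only if the amplitude of the pulse, which is Gaussian, lies in a very short interval.
3. The solution therefore typically loses only a factor $\kappa^{C}$ in time $\ell$. This is a decay rate of order one.

Polynomial losses affect only the constant $C$, so all our estimates can be crude.

The idea of feeding the modes $|n|\le\sqrt2$ through interactions of two high frequencies comes from [HPRY], and Lemma 2 is a version of their non-degeneracy computation. Lemma 1 is the classical Dirichlet quotient argument from backward uniqueness; see [BT, MD]. Conditioning on all but one Gaussian coordinate is also a classical device.

Throughout, $c,C>0$ depend only on $\alpha$ and $\sigma$.

## 2. Preliminaries

### The velocity

Since $\alpha>10$, $W$ is a Wiener process in $H^4$. We use the following standard facts about (1); see [KS, Chapters 2 and 3].

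- For every $u_0\in L^2$ and every continuous $H^4$-valued path $W$ with $W_0=0$, there is a unique solution in $C_tL^2\cap L^2_{\rm loc}H^1$. It depends measurably and non-anticipatively on $(u_0,W)$.
- There is exactly one invariant probability measure $\mu$.

The only moment bound we need is
$$\int\|u\|_5^2\,d\mu(u)<\infty. \tag{3}$$
This is also standard, and we recall the proof. Start (1) from $0$. Since $\langle u\cdot\nabla u,u\rangle_1=0$, Itô's formula gives $\sup_t\mathbb E\|u_t\|_1^{10}<\infty$. The usual commutator and interpolation inequalities give
$$|\langle u\cdot\nabla u,u\rangle_4|\le C\|\nabla u\|_{L^\infty}\|u\|_4^2\le C\|u\|_1^{5/4}\|u\|_5^{7/4}\le\tfrac12\|u\|_5^2+C\|u\|_1^{10}.$$
Itô's formula for $\|u\|_4^2$, applied to Galerkin approximations, now yields $\int_0^T\mathbb E\|u_t\|_5^2\,dt\le CT$. The time-averaged laws thus converge to $\mu$, and (3) follows by lower semicontinuity.

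### One equation for both cases

Let $N(u,v)=\mathbf P(u\cdot\nabla v+v\cdot\nabla u)$, so that the nonlinearity in (1) is $\frac12N(u,u)$.

- In case (A), put $f=\varrho$ and $B(u,f)=u\cdot\nabla f$.
- In case (L), let $f$ be the velocity field with $\operatorname{curl}f=\varrho$, and put $B=N$.

In both cases $\|f\|\le\|\varrho\|$ and
$$\partial_tf+B(u,f)=\kappa\Delta f. \tag{4}$$
It therefore suffices to bound $\|f_t\|$ from below.

There is an absolute constant $C_0\ge1$ such that, in both cases and for all integers $|m|\le4$,
$$|\langle B(u,f),f\rangle_m|\le\tfrac14C_0\|u\|_5\|f\|_m^2,\qquad \|B(u,f)\|_{m-1}\le C\|u\|_5\|f\|_m, \tag{5}$$
$$\|B(u,f)\|_{-3}\le C\|u\|\,\|f\|. \tag{6}$$

To see this, note that up to $\mathbf P$, $B(u,f)$ is the divergence of a product of $u$ and $f$. Its $k$-th Fourier coefficient is thus at most $2|k|\|u\|\|f\|$, which gives (6).

Multiplication by an $H^4$ function is bounded on $H^m$ for $|m|\le4$. This gives the second bound in (5), and handles the term $f\cdot\nabla u$ in the first.

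For the term $u\cdot\nabla f$ with $m\ge0$, use Leibniz's rule and $H^2\subset L^\infty$. The top-order term vanishes because $\operatorname{div}u=0$. For $m<0$, put $h=(-\Delta)^mf$ and use $\langle u\cdot\nabla f,f\rangle_m=-\langle u\cdot\nabla h,h\rangle_{-m}$.

### Two deterministic lemmas

Let $u\in L^2_{\rm loc}H^5$ be any velocity field. By (5), equation (4) is well posed in $L^2$ and in $H^1$. Let $S_{s,t}$ be its solution operator, and put
$$a(t)=C_0(1+\|u_t\|_5),\qquad A(s,t)=\int_s^ta,\qquad Q_m(t)=\frac{\|f_t\|_{m+1}^2}{\|f_t\|_m^2},\qquad Q=Q_0.$$
Note that $a\ge1$ and $Q_m\ge1$.

**Lemma 1.** *Let $m\in\{0,-4\}$, and let $f$ solve (4) with $0\ne f_s\in L^2\cap H^{m+1}$. For all $t\ge s$ we have $f_t\ne0$, and:*

(a) $\displaystyle\Big|\log\frac{\|f_s\|_m}{\|f_t\|_m}-\kappa\int_s^tQ_m\Big|\le A(s,t)$. *In particular,* $\|f_t\|_m\le e^{A(s,t)}\|f_s\|_m$.

(b) $Q_m(t)\le e^{A(s,t)}Q_m(s)$.

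(c) *If $A(s,t)\le1$, then* $\|f_t-f_s\|_m\le C\sqrt{A(s,t)}\,\|f_s\|_{m+1}$.

*Proof.* As long as $f\neq0$, the energy identity and (5) give
$$\Big|\frac d{dt}\log\|f\|_i+\kappa Q_i\Big|\le\frac a4,\qquad i=m,\ m+1. \tag{7}$$
This proves (a). By Cauchy–Schwarz, $Q_{m+1}\ge Q_m$. Subtracting the two cases of (7) therefore gives $\frac d{dt}\log Q_m\le a$, which is (b). Together, (a) and (b) bound $\|f\|_m$ from below, so $f$ never vanishes.

For (c), (7) shows that $\|f\|_{m+1}\le C\|f_s\|_{m+1}$ on $[s,t]$. Then (4) and (5) give $\|f_t-f_s\|_{m-1}\le CA(s,t)\|f_s\|_{m+1}$. Apply $\|h\|_m^2\le\|h\|_{m-1}\|h\|_{m+1}$ to $h=f_t-f_s$. ∎

The next lemma supplies the spatial profile of the pulse.

**Lemma 2.** *Let $R\ge8$, $\|f\|=1$ and $\|f\|_1^2\le R$. There is a real velocity field $V$ with frequencies $|k|\le R$ such that $\|V\|\le1$ and $\|B(V,f)\|_{-4}\ge c$.*

*Proof.* The modes $|j|\le R/2$ carry at least half of $\|f\|^2$. The eight lattice vectors $n$ with $0<|n|\le\sqrt2$ have equally spaced directions, so every $j\ne0$ makes an angle in $[5\pi/8,7\pi/8]$ with one of them. Hence there are one such $n$ and a set $J$ of modes $0<|j|\le R/2$, each making such an angle with $n$, for which
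$$\sum_{j\in J}|\hat f(j)|^2\ge\tfrac1{16}.$$

For $j\in J$ put $k=n-j$. Then $0<|k|\le\min(R,3|j|)$, and the angle condition gives
$$|n\cdot k^\perp|=|n\cdot j^\perp|\ge c|j|,\qquad |n\cdot(j-k)|=|n|^2-2n\cdot j\ge c|j|.$$
Let $E_k=|k|^{-1}k^\perp e^{ik\cdot x}$. The $n$-th Fourier coefficient of $B(E_k,f)$ has modulus
$$\frac{|n\cdot k^\perp|}{|k|}\,|\hat f(j)|\quad\text{in case (A)},\qquad \frac{|n\cdot k^\perp|}{|k|}\,\frac{|n\cdot(j-k)|}{|n|\,|j|}\,|\hat f(j)|\quad\text{in case (L)}.$$
For the second formula, write $\hat f(j)=\phi\,j^\perp/|j|$. Before applying $\mathbf P$, the coefficient is $i\phi\,(n\cdot k^\perp)(j-k)^\perp/(|j||k|)$, and $\mathbf P$ projects it onto $n^\perp$.

Both moduli are at least $c|\hat f(j)|$. The linear map $V\mapsto\widehat{B(V,f)}(n)$ has one-dimensional range, and the $E_k$ are orthonormal. Its norm on their complex span is therefore at least $c\big(\sum_J|\hat f(j)|^2\big)^{1/2}\ge c/4$. Take a unit vector attaining this norm. Either its real part or its imaginary part is the required $V$. ∎

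## 3. A small-ball estimate

From now on, $u$ is the stationary solution of (1), and $f$ solves (4) with deterministic nonzero $f_0\in H^1$. By (3), $\mathbb E\,a(t)^2\le C$.

**Proposition 3.** *Let $p=22\alpha+4$. For all $R\ge e^\ell$, $s\ge0$ and $T\ge1/R$,*
$$\mathbb P\Big(A(s,s+T)\le\ell,\ \ Q(s)\le R,\ \ \|f_{s+T}\|\le R^{-p}\|f_s\|\Big)\le CR^{-3}.$$

*Proof.* By enlarging $C$, we may assume that $R$ exceeds any given constant. Shift time so that $s=0$, and normalise $\|f_0\|=1$. Now $f_0$ is random, but $(u_0,f_0)$ is independent of the future noise increments, which we again call $W$.

**Step 1: discarding a rare event.** Let $\tau=R^{-22}$, and let $\bar u$ be the projection of $u_0$ onto the frequencies $|k|\le1/\tau$. Put
$$\Gamma=A(0,\tau)+\tau\|u_0\|_1+\sup_{t\le\tau}\|u_t-\bar u\|_1.$$
By (1),
$$\|u_t-\bar u\|_1\le\tau\|u_0\|_2+C\int_0^ta^2+\|W_t\|_1.$$
Hence $\mathbb E\Gamma\le C\sqrt\tau$, and Markov's inequality gives $\mathbb P(\Gamma>R^{-8})\le CR^{-3}$.

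Now condition on $(u_0,f_0)$. We may assume $\|f_0\|_1^2\le R$ and $\|u_0\|_1\le1/\tau$. Let $\mathcal E$ be the set of noise paths for which $u\in L^2(0,T;H^5)$ and
$$A(0,T)\le\ell,\qquad \Gamma\le R^{-8},\qquad \|f_T\|\le R^{-p}.$$
It suffices to prove that $\mathbb P(W\in\mathcal E)\le CR^{-3}$ for each such fixed $(u_0,f_0)$.

**Step 2: one Gaussian coordinate.** Take $V$ from Lemma 2, applied to $f_0$. By Sobolev embedding, every velocity field $z$ satisfies
$$\|N(z,V)\|\le C\|z\|_1\|V\|_2\le CR^2\|z\|_1. \tag{8}$$
Choose a smooth $\chi\ge0$ supported in $(0,\tau)$ with $\int\chi=1$, $\chi\le C/\tau$ and $|\chi'|\le C/\tau^2$. Define the deterministic force
$$g_t=\chi'(t)V+\chi(t)\big(N(\bar u,V)-\Delta V\big),\qquad G_t=\int_0^tg.$$
It is designed to add the pulse $\chi V$ to the velocity.

The force $g$ is not zero, because $V\ne0$ and $\chi,\chi'$ are linearly independent. Its frequencies are at most $2/\tau$, and $\|g_t\|\le C\tau^{-3}$ by (8). Therefore
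$$0<\gamma:=\frac1\sigma\Big(\int_0^\tau\|g_t\|_{\alpha/2}^2\,dt\Big)^{1/2}\le C\tau^{-\alpha/2-3}\le CR^{22\alpha}.$$
The Gaussian variable
$$\zeta=(\sigma\gamma)^{-2}\int_0^\tau\langle g_t,dW_t\rangle_{\alpha/2}$$
has variance $\gamma^{-2}$, so its density is at most $\gamma$. Also $\mathbb E[\zeta W_t]=\gamma^{-2}G_t$, so $\zeta$ is independent of $W-\zeta G$.

We will prove the following deterministic statement:
$$\text{if }W\in\mathcal E\text{ and }W+\theta G\in\mathcal E,\quad\text{then}\quad|\theta|\le CR^{1-p}. \tag{9}$$
Given $W-\zeta G$, it confines $\zeta$ to an interval of length $CR^{1-p}$ on the event $\{W\in\mathcal E\}$. Thus $\mathbb P(W\in\mathcal E)\le C\gamma R^{1-p}\le CR^{-3}$, as required.

To prove (9), let $(u,f)$ and $(\tilde u,\tilde f)$ be the solutions driven by the two paths. For both of them, $e^{A(0,T)}\le e^\ell\le R$. Also $\tau\le T\le A(0,T)\le R$.

**Step 3: the response of the velocity.** Write $\tilde u-u=\theta\chi V+r$ and $u^*=(u+\tilde u)/2$. Subtract the two copies of (1). Since $N$ is symmetric, we get
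$$\partial_tr+N(u^*,r)-\Delta r=-\theta\chi\,N(u^*-\bar u,V),\qquad r_0=0.$$
By convexity, $u^*$ also satisfies $A(0,T)\le\ell$ and $\sup_{t\le\tau}\|u^*_t-\bar u\|_1\le R^{-8}$. Apply Duhamel's formula, (8), and Lemma 1(a) with $B=N$ and diffusivity $1$. This gives
$$\sup_{t\le T}\|r_t\|\le R\cdot|\theta|\cdot CR^2\cdot R^{-8}=C|\theta|R^{-5}. \tag{10}$$

**Step 4: the response of $f$.** Let $b=B(V,f_0)\in L^2$, and let $S$ be the solution operator for $u$. By Lemma 2 and (6),
$$c\le\|b\|_{-4}\le\|b\|_{-3}\le C.$$
Apply Lemma 1 with $m=-4$ to the solution $S_{0,t}b$. By part (b) and $a\ge1$, its quotient satisfies
$$\kappa\int_0^TQ_{-4}\le C\kappa\int_0^Ta(t)\,e^{A(0,t)}\,dt\le C\kappa e^\ell\le C.$$
This is the reason for our choice of $\ell$. Part (a) now gives
$$\|S_{0,T}b\|_{-4}\ge ce^{-\ell}\ge c/R. \tag{11}$$

By Duhamel's formula, $f_T-\tilde f_T=\int_0^TS_{t,T}B(\tilde u_t-u_t,\tilde f_t)\,dt$. Since $\int\chi=1$, this can be written as
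$$
\begin{aligned}
f_T-\tilde f_T-\theta S_{0,T}b
={}&\theta\int_0^\tau\chi(t)\,S_{t,T}\big[B(V,\tilde f_t-f_0)+(b-S_{0,t}b)\big]\,dt\\
&+\int_0^TS_{t,T}B(r_t,\tilde f_t)\,dt.
\end{aligned}
$$
We estimate the right side in $H^{-4}$, where $S_{t,T}$ has norm at most $R$.

For $t\le\tau$, Lemma 1(c) gives $\|\tilde f_t-f_0\|\le CR^{-7/2}$ and $\|b-S_{0,t}b\|_{-4}\le CR^{-4}$. By (6), the first term is at most $C|\theta|R^{-5/2}$.

By (6), (10) and $\|\tilde f_t\|\le R$, the second term is at most $T\cdot R\cdot C|\theta|R^{-5}\cdot R\le C|\theta|R^{-2}$.

Combining these bounds with (11), we get for large $R$
$$2R^{-p}\ge\|f_T-\tilde f_T\|_{-4}\ge|\theta|\big(cR^{-1}-CR^{-2}\big)\ge\frac{c|\theta|}{2R}.$$
This proves (9), and with it the proposition. ∎

## 4. Proof of the Theorem

For $j\ge0$, let $I_j=[j\ell,(j+1)\ell]$ and
$$D_j=\log^+\frac{\|f_{j\ell}\|}{\|f_{(j+1)\ell}\|},\qquad q_j=\log Q(j\ell),\qquad K_j=\Big(\ell\int_{I_j}a^2\Big)^{1/2}.$$
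Then $q_j\ge0$, $\ \ell\le\int_{I_j}a\le K_j$, and $\mathbb EK_j^2\le C\ell^2$. We bound $D_j$ in terms of $q_j$, and then $q_{j+1}$ in terms of $D_j$.

**The frequency controls the decay.** Fix $j$ and drop it from the notation. For an integer $R\ge e^\ell$, divide $I$ into $R$ equal cells. Apply Proposition 3 to each of the at most $R^2$ pairs of grid points. With probability at least $1-C/R$, none of the corresponding events occurs.

Suppose that this is the case and that $q+2K\le\log R$. Then $Q\le R$ throughout $I$, by Lemma 1(b). By Cauchy–Schwarz, the integral of $a$ over any cell is at most
$$K/\sqrt R\le Ke^{-K}\le\ell/2.$$
Group the cells, from left to right, into maximal blocks on which $\int a\le\ell$. Every block except the last has $\int a>\ell/2$, so there are at most $1+2K/\ell\le3K/\ell$ blocks. Across each block, $\log\|f\|$ drops by at most $p\log R$. Hence
$$Y:=\frac{\ell D}{3pK}\le\log R.$$

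We have shown that
$$\mathbb P(Y>\log R)\le\mathbb P(q+2K>\log R)+C/R.$$
This also holds for $1\le R<e^\ell$, because the probability on the right is then $1$. Taking $R=\lfloor e^y\rfloor$ gives
$$\mathbb P(Y>y)\le\mathbb P(q+2K+1>y)+Ce^{-y},\qquad y\ge0.$$
Integrating against $2y\,dy$ yields $\mathbb EY^2\le C\ell^2+C\,\mathbb Eq^2$. Since $D=3p(K/\ell)Y$, Cauchy–Schwarz gives
$$\mathbb ED_j\le C\ell+C\big(\mathbb Eq_j^2\big)^{1/2}. \tag{12}$$

**The decay controls the next frequency.** By Lemma 1(b) and then Lemma 1(a),
$$\kappa\ell\,e^{q_{j+1}-K_j}\le\kappa\int_{I_j}Q\le D_j+K_j. \tag{13}$$
Take logarithms, and use $\log(1/\kappa)\le K_j$ and $\log x\le\sqrt x$. This gives
$$q_{j+1}\le3K_j+\sqrt{D_j}.$$

**Conclusion.** Insert the last bound into (12). Since $\ell\ge1$,
$$\mathbb ED_{j+1}\le C\ell+C\sqrt{\mathbb ED_j}\le C'\ell+\tfrac12\mathbb ED_j.$$
Also $\mathbb ED_0<\infty$ by (12), because $q_0$ is deterministic. Therefore
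$$\limsup_{j\to\infty}\mathbb ED_j\le2C'\ell. \tag{14}$$

We have $\log\|\varrho_{n\ell}\|\ge\log\|f_{n\ell}\|\ge\log\|f_0\|-\sum_{j<n}D_j$. So, almost surely,
$$-\lambda_1^\kappa\le\liminf_{n\to\infty}\frac1{n\ell}\sum_{j<n}D_j.$$
Fatou's lemma and (14) give $\lambda_1^\kappa\ge-2C'$, and $C'$ does not depend on $\kappa$.

Finally, (13) and (14) give $\limsup_j\kappa\,\mathbb E\int_{I_j}Q\le C\ell$. In case (A) we have $Q=\|\nabla\varrho\|^2/\|\varrho\|^2$, and averaging over $j$ proves (2). ∎
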